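\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\run}[1]{\xrightarrow{#1}}
\newcommand{\acc}{\mathsf{acc}}
\DeclareMathOperator{\rev}{rev}

\title{Deciding Regularity of Deterministic Pushdown Automata\\ in Polynomial Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of deciding whether a deterministic pushdown automaton accepts a regular language. The best known algorithm, given by Valiant in 1975, takes doubly exponential time. We prove that polynomial space suffices. The proof rests on a polynomial time transformation that turns every deterministic pushdown automaton into one with a regular language, and that preserves the language whenever it was regular to begin with. It follows that a regular language given by a deterministic pushdown automaton has an unambiguous finite automaton of singly exponential size, although its smallest deterministic finite automaton can be doubly exponential. We also show that regularity has the same complexity, up to polynomial time reductions, as equivalence of deterministic pushdown automata that accept regular languages.

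\medskip\noindent
\textbf{Keywords:} deterministic pushdown automata, regularity problem, unambiguous automata, descriptional complexity
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper is about the \emph{regularity problem} for deterministic pushdown automata (DPDAs): given such an automaton, decide whether some finite automaton accepts the same language. For nondeterministic pushdown automata the question is undecidable \citep{BPS61}. We first recall what is known in the deterministic case and then state our results.

\citet{Ste67} proved decidability by bounding the size of an equivalent deterministic finite automaton, if there is one. \citet{Val75} lowered both this size and the running time to a double exponential. To our knowledge, the doubly exponential time bound has not been improved since. Two facts stand in the way. First, \citet{MF71} gave DPDAs with regular languages whose smallest deterministic finite automata are doubly exponential, so a faster algorithm cannot build that automaton. Second, the problem generalizes to nondeterministic pushdown automata with deterministic $\eps$-moves, where one asks for a weakly bisimilar finite system. This generalization was shown decidable by \citet{Jan20}, and \citet{GP23} proved that it is \textsc{2ExpTime}-complete.

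Better bounds are known for restricted models. \citet{BGJ14} treat real-time one-counter automata. \citet{LS19} give a polynomial time test for deterministic visibly pushdown automata and use it to decide whether a binary automatic relation is recognizable. The link is that a binary relation $R$ is recognizable exactly if $L_R=\{\rev(u)\#v\mid (u,v)\in R\}$ is regular \citep{CCG06}. For binary deterministic rational relations, Valiant's algorithm gave the best bound for recognizability until \citet{BG23} found a polynomial time procedure.

We return to unrestricted DPDAs and obtain three results.
\begin{enumerate}
\item[(1)] The regularity problem for DPDAs is in \textsc{PSpace} (Theorem~\ref{thm:main}).
\item[(2)] From a DPDA $\A$ one can compute in polynomial time a DPDA $\B$ such that $L(\B)$ is always regular, and $L(\B)=L(\A)$ if $L(\A)$ is regular (Theorem~\ref{thm:remove}). In that case $L(\A)$ has an unambiguous finite automaton of singly exponential size (Corollary~\ref{cor:ufa}).
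\item[(3)] The regularity problem for DPDAs and the equivalence problem for DPDAs with regular languages reduce to each other in polynomial time (Theorem~\ref{thm:equiv}).
\end{enumerate}

Result~(1) puts the problem in singly exponential time. By the time hierarchy theorem, it is therefore strictly easier than its generalization to weak bisimilarity. Table~\ref{tab:overview} summarizes the situation.

\begin{table}[ht]
\centering\small
\begin{tabular}{lll}
\hline
Input & Complexity & Source\\
\hline
deterministic real-time one-counter automaton & in \textsc{NL} & \citet{BGJ14}\\
deterministic visibly pushdown automaton & in \textsc{P} & \citet{LS19}\\
$L_R$ for a deterministic rational relation $R$ & in \textsc{P} & \citet{BG23}\\
DPDA & in \textsc{2ExpTime} & \citet{Val75}\\
DPDA & in \textsc{PSpace} & Theorem~\ref{thm:main}\\
nondeterministic pushdown automaton & undecidable & \citet{BPS61}\\
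\hline
\end{tabular}
\caption{The regularity problem for classes of pushdown automata.}
\label{tab:overview}
\end{table}

Result~(2) is the core of the paper. It shows that the second exponential in the examples of \citet{MF71} is due to the determinism of the finite automaton. We know of no earlier bound for nondeterministic finite automata that is better than the doubly exponential one. The construction looks for a cycle in which the automaton pops its stack while reading input. If the language is regular, then many copies of the popped word can be inserted into the stack without effect. We build this insertion into the rules for one pair of a state and a stack symbol, which afterwards never pops. After polynomially many such steps no cycle of this kind remains.

Several ingredients come from earlier work. Repeating a stack factor until its effect under $\eps$-moves stabilizes goes back to \citet{Ste67} and \citet{Val75}, and pumping such a factor is central to \citet{Jan20} and \citet{GP23}. Replacing a configuration by a presumably equivalent one is a familiar device in equivalence algorithms \citep{Val74,Sen01}. Section~\ref{sec:free} adapts the translation of non-self-embedding grammars into finite automata \citep{Cho59,AGV03} and the counting method for unambiguous automata \citep{SH85,Tze96}. Our contribution is the elimination procedure and the way its outcome is verified.

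Concerning result~(3), the procedure of \citet{Jan20} calls an equivalence test, but it is not a polynomial time reduction. \citet{BG23} reduce recognizability to equivalence for deterministic multitape automata. We do not determine the exact complexity of regularity: the only lower bound we know is the \textsc{P}-hardness inherited from the emptiness problem. We do show that a conjecture on matrix identities would give a randomized polynomial time algorithm.

Section~\ref{sec:prelim} fixes the notation and a normal form. Section~\ref{sec:free} treats automata without the cycles mentioned above. Section~\ref{sec:reg} contains the transformation and the regularity test, and Section~\ref{sec:vs} compares regularity with equivalence and with identity testing. Open questions are collected in Section~\ref{sec:conclusion}.

\section{Preliminaries}\label{sec:prelim}

The empty word is $\eps$, and $\rev(u)$ is the reversal of $u$. The \emph{residual} of a language $L$ by a word $w$ is $w^{-1}L=\{z\mid wz\in L\}$. A regular language has finitely many residuals. A nondeterministic finite automaton, possibly with several initial states, is \emph{unambiguous} if no word has two accepting runs. We use context-free grammars as in \citet{HU79}. A nonterminal is \emph{useful} if it occurs in a derivation of a terminal word from the start symbol.

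A \emph{straight-line program} over an alphabet $\Gamma$ is an acyclic list of definitions $U\to U_1U_2$, one for each variable $U$, where $U_1$ and $U_2$ are variables or letters of $\Gamma$. Every variable denotes one word, with which we identify it. A power $\eta^k$ can be defined with $O(|\eta|+\log k)$ variables.

\subsection{Deterministic Pushdown Automata}

The input of the regularity problem is a DPDA in the usual sense \citep{HU79}. It accepts by final state, and its $\eps$-moves are not restricted beyond determinism. Its size is the length of its description. In the proofs we use the following form.

\begin{definition}\label{def:normal}
A \emph{normalized DPDA} is a tuple $\A=(Q,\Sigma,\Gamma,q_0,\bot,\Delta,F)$ with states $Q$, input alphabet $\Sigma$, stack alphabet $\Gamma$, initial state $q_0$, bottom symbol $\bot\in\Gamma$, and rules $\Delta$. Let $\Gamma_0=\Gamma\setminus\{\bot\}$. A \emph{head} is a pair $pX$ with $p\in Q$ and $X\in\Gamma$. Each head is of one of two kinds.
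\begin{itemize}
\item A \emph{silent} head $pX$ has $X\neq\bot$ and a single rule $pX\run{\eps}q$ with $q\in Q$.
\item A \emph{reading} head $pX$ has exactly one rule $pX\run{a}q\alpha$ for each $a\in\Sigma$. Here either $\alpha\in\Gamma_0^*X$, or $\alpha=\eps$ and $X\neq\bot$.
\end{itemize}
The set $F$ of \emph{accepting} heads contains only reading heads. The nonempty words $\alpha$ in the rules are given by a straight-line program, which counts towards the size of $\A$. A head is \emph{popping} if it is silent or has a rule with $\alpha=\eps$.
\end{definition}

Stacks are written with the top on the left. A rule $pX\run{a}q\alpha$ with $a\in\Sigma\cup\{\eps\}$ gives the moves $pX\gamma\run{a}q\alpha\gamma$ for all $\gamma\in\Gamma^*$. So a move either pops the top symbol or pushes a word on top of it, and symbols are never rewritten. We write $p\alpha\run{w}q\beta$ for a run with input $w$. The stacks in this notation need not contain $\bot$, and no move is possible from the empty stack. A run remains valid if the same word is appended to all its stacks.

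A \emph{configuration} is a word $p\gamma$ with $p\in Q$ and $\gamma\in\Gamma_0^*\bot$. It is \emph{reachable} if there is a run to it from $q_0\bot$. The language $L_\A(c)$ of a configuration $c$ consists of the inputs of all runs from $c$ that end with an accepting head, and $L(\A)=L_\A(q_0\bot)$. By determinism, and since accepting heads are reading,
\begin{equation}\label{eq:res}
c\run{w}d\quad\text{implies}\quad L_\A(d)=w^{-1}L_\A(c).
\end{equation}

Let $C$ be a set of configurations that is closed under the moves of $\A$. For a map $K\colon C\to 2^{\Sigma^*}$ define the map $\Phi_\A K$ as follows. If $c$ has a silent head and $c\run{\eps}d$ is its move, then $(\Phi_\A K)(c)=K(d)$. If $c$ has a reading head and $c\run{a}c_a$ are its moves, then
\[
(\Phi_\A K)(c)=\{\eps\mid\text{the head of $c$ is in $F$}\}\cup\bigcup_{a\in\Sigma}a\,K(c_a).
\]

\begin{lemma}\label{lem:unique}
We have $\Phi_\A K=K$ if and only if $K(c)=L_\A(c)$ for all $c\in C$.
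\end{lemma}
\begin{proof}
The map $L_\A$ is a fixed point by its definition. For any fixed point $K$, the equivalence of $w\in K(c)$ and $w\in L_\A(c)$ follows by induction on $|w|$ and, for fixed $w$, on the stack height of $c$. The inner induction applies because a silent move lowers the stack.
\end{proof}

\subsection{Reachable Configurations}

We rely on the following standard result.

\begin{proposition}[\citealp{BEM97,EHRS00}]\label{prop:post}
Given an ordinary pushdown automaton, a state $p$, and a stack word $\alpha$, one can compute in polynomial time a finite automaton accepting exactly the words $q\beta$ that can be reached from $p\alpha$.
\end{proposition}

A normalized DPDA is simulated by an ordinary DPDA of polynomial size. It uses the variables of the straight-line program as additional stack symbols and expands a variable by an $\eps$-move when it is on top. Hence we can decide in polynomial time whether a normalized DPDA has a run $pXY\run{u}rY$ for some $u$. With one more bit in the state, we can also require $u\neq\eps$.

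The next lemma gives the converse translation. It also makes reachability depend only on the head and on adjacent stack symbols. The normalization of $\eps$-moves in its proof is folklore.

\begin{lemma}\label{lem:normal}
From a DPDA one can compute in polynomial time a normalized DPDA $\A$ with the same language and at least two states, a set $H$ of heads, and a set $E\subseteq\Gamma_0\Gamma$, such that the set of reachable configurations of $\A$ is
\begin{equation}\label{eq:local}
C=\{pX_1\cdots X_k\mid pX_1\in H,\ X_iX_{i+1}\in E\text{ for }1\le i<k,\ X_k=\bot\},
\end{equation}
and every element of $H$ is the head of a configuration in $C$.
\end{lemma}
\begin{proof}
By routine constructions we may assume the following. The bottom symbol is never removed, and there is a rejecting sink state different from $q_0$. Every head has either one $\eps$-move or one move per letter. A move pops the top symbol or pushes a possibly empty word on top of it; to achieve this, keep the top symbol of the original stack in the state. Finally, $\eps$-moves lead from final states only to final states; to achieve this, remember whether a final state has occurred since the last input letter.

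For each head $pX$, follow the $\eps$-moves from $pX$. There are three possible outcomes.
\begin{itemize}
\item They pop $X$ and arrive in a state $q$. We make $pX$ silent, with the rule $pX\run{\eps}q$.
\item They stop in some $q\beta X$ whose head reads input. We make $pX$ reading, with the rule $pX\run{a}r\alpha$ for each move $q\beta X\run{a}r\alpha$. The head is accepting if $q$ is final.
\item They continue forever. We make $pX$ reading and send every letter to the sink. The head is accepting if the infinite run visits a final state.
\end{itemize}
Proposition~\ref{prop:post}, applied to the $\eps$-moves alone, determines the outcome and the required data. In the second case $q\beta X$ is the only word with a reading head that the resulting finite automaton accepts, so it has polynomial length. We obtain a normalized DPDA with the same language whose rules are written out explicitly.

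Next we annotate the stack symbols. In each rule $\rho$ of the form $pX\run{a}qY_1\cdots Y_mX$, replace $Y_j$ by $(Y_j,\rho,j)$. An annotated symbol behaves like its first component, and the $X$ on the right-hand side keeps its annotation. Call the result $\A$, and let $C$ be its set of reachable configurations. We claim that
\[
p\alpha Z\gamma\in C\ \text{ and }\ p'\alpha'Z\gamma'\in C\quad\text{imply}\quad p\alpha Z\gamma'\in C.
\]
This is trivial for $Z=\bot$. Otherwise the annotation of $Z$ determines the state $q$ and the word $\beta$ above $Z$ immediately after $Z$ is pushed. The history of the first configuration contains a run from $q\beta Z$ to $p\alpha Z$. The history of the second shows that $q\beta Z\gamma'$ is reachable. Together they prove the claim.

Let $H$ be the set of heads of configurations in $C$, and let $E$ be the set of factors of length two of their stacks. Both sets are computable by Proposition~\ref{prop:post}. The inclusion from left to right in~\eqref{eq:local} is clear. For the converse, the claim shows by induction on $i$ that some configuration in $C$ begins with $pX_1\cdots X_i$. For $i=k$ this configuration is $pX_1\cdots X_k$ itself, because $X_k=\bot$.
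\end{proof}

\section{The Equivalence Problem for Descent-Free Automata}\label{sec:free}

In this section we introduce the automata that our transformation produces. We show that their languages are regular and can be compared in polynomial space.

\begin{definition}\label{def:descent}
A \emph{descent} of a normalized DPDA at the head $qX$ is a run
\[
qX\eta\run{w}qX\qquad\text{with }\eta\neq\eps\text{ and }w\neq\eps.
\]
It \emph{starts in} every configuration of the form $qX\eta\gamma$. The automaton is \emph{descent-free} if no descent starts in a reachable configuration.
\end{definition}

A descent pops all symbols of $X\eta$ but the last. So $\eta$ ends with $X$, and $X\eta$ does not contain $\bot$. A descent-free automaton may still build arbitrarily high stacks and search through them by silent moves.

\begin{lemma}\label{lem:grammar}
From a descent-free automaton $\D$ one can compute in polynomial time an unambiguous grammar in Chomsky normal form for $L(\D)\setminus\{\eps\}$ in which every useful nonterminal $A$ satisfies
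\begin{equation}\tag{$\star$}\label{eq:star}
A\Rightarrow^+xAy\ \text{ with }x,y\in\Sigma^*\quad\text{implies}\quad y=\eps.
\end{equation}
\end{lemma}
\begin{proof}
We use the triple construction. The nonterminals are $[p,U,t]$, where $p\in Q$, $t\in Q\cup\{\acc\}$, and $U$ is a stack symbol or a variable of the straight-line program. The start symbol is $[q_0,\bot,\acc]$. The productions are
\begin{align*}
[p,X,q]&\to a &&\text{for each rule }pX\run{a}q,\ a\in\Sigma\cup\{\eps\},\\
[p,X,t]&\to a\,[q,U,t] &&\text{for each rule }pX\run{a}qU,\\
[p,X,\acc]&\to\eps &&\text{for }pX\in F,\\
[p,U,t]&\to[p,U_1,q]\,[q,U_2,t] &&\text{for }U\to U_1U_2\text{ and }q\in Q,\\
[p,U,\acc]&\to[p,U_1,\acc] &&\text{for }U\to U_1U_2.
\end{align*}
Derivation trees from $[p,U,q]$ correspond bijectively to runs $pU\run{w}q$ that empty the stack. Those from $[p,U,\acc]$ correspond to runs from $pU$ that end with an accepting head. In both cases a run from $pU_1U_2$ is split at the moment, if there is one, at which the last symbol of $U_1$ is popped. By determinism each $w$ labels at most one such run. So the grammar is unambiguous and generates $L(\D)$.

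We verify~\eqref{eq:star}. A nonterminal with third component $\acc$ occurs only at the right end of productions for nonterminals of the same kind, so it satisfies~\eqref{eq:star}. Suppose that another useful nonterminal violates~\eqref{eq:star}. The straight-line program is acyclic, so the path between its two occurrences contains a nonterminal $[p,X,q]$ with $X\in\Gamma$ and $q\in Q$. Rotating the cycle gives $[p,X,q]\Rightarrow^+x\,[p,X,q]\,y$ with $y\neq\eps$.

By induction on the derivation, $[p,U,q]\Rightarrow^*x\,[p',U',q']\,y$ implies that $pU\run{x}p'U'\eta$ and $q'\eta\run{y}q$ for some word $\eta$. Together with the usefulness of $[p,X,q]$, this gives a reachable configuration $pX\gamma$ and runs
\[
pX\run{x}pX\eta,\qquad pX\run{z}q,\qquad q\eta\run{y}q.
\]
Since $y\neq\eps$, the word $\eta$ is nonempty. The first run shows that it ends with $X$. Split the third run before its last move, as $q\eta\run{y_1}rX\run{y_2}q$. Then $rX\eta\run{y_2y_1}rX$ is a descent. It starts in a reachable configuration, because
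\[
pX\gamma\run{xx}pX\eta\eta\gamma\run{z}q\eta\eta\gamma\run{y_1}rX\eta\gamma.
\]
This contradicts the assumption on $\D$.

Finally, introduce a nonterminal for each letter, and remove the empty productions and then the chain productions in the usual way. This takes polynomial time, as right-hand sides have length at most two. Every new derivation tree arises from an old one by erasing the subtrees with empty yield and contracting chains, so unambiguity is preserved. Every new production for an old nonterminal abbreviates an old derivation, and the nonterminals for letters are not recursive. So~\eqref{eq:star} is preserved too.
\end{proof}

\begin{lemma}\label{lem:ufa}
If $\D$ is descent-free and has size $n$, then $L(\D)$ is accepted by an unambiguous finite automaton whose states are strings of length $n^{O(1)}$. Its transitions, initial states, and final states can be recognized in space $n^{O(1)}$.
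\end{lemma}
\begin{proof}
Take the grammar of Lemma~\ref{lem:grammar}. We may assume that its language is nonempty and that all its $m$ nonterminals are useful. Consider a path from the root of a derivation tree. Look at the root and at the nodes of the path that are left children in a binary production. These nodes carry distinct nonterminals. Indeed, a right sibling lies between any two of them and yields a nonempty word, so a repetition would violate~\eqref{eq:star}. Hence the path turns left at most $m-1$ times.

A sentential form of a leftmost derivation consists of a terminal word, the current nonterminal, and one pending right sibling for each left turn. So it contains at most $m$ nonterminals.

The states of the finite automaton are the sequences of at most $m$ nonterminals. There is an $a$-transition from $\xi$ to $\xi'$ if a leftmost derivation leads from $\xi$ to $a\xi'$ by binary productions followed by one terminal production. This can be checked by exhaustive search, since at most $m$ binary productions are used. The start symbol is initial and the empty sequence is final.

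Every leftmost derivation of a word determines an accepting run, namely its sequences of nonterminals after each terminal production. Every accepting run arises in this way. Thus the automaton is unambiguous and accepts $L(\D)\setminus\{\eps\}$. If $\eps\in L(\D)$, we also make the empty sequence initial.
\end{proof}

\begin{lemma}\label{lem:pspace}
Equivalence of descent-free automata is decidable in polynomial space. If two such automata of total size $n$ are not equivalent, then they differ on a word of length at most $2^{n^{O(1)}}$.
\end{lemma}
\begin{proof}
Let $L_1,L_2$ be the two languages, and let $N=2^{n^{O(1)}}$ bound the number of states of their automata from Lemma~\ref{lem:ufa}. The product of these automata is an unambiguous automaton for $L_3=L_1\cap L_2$. For $i=1,2,3$, let the matrix $M_i$ count the transitions between each pair of states of the $i$-th automaton. Let $u_i$ and $v_i$ be the indicator row and column vectors of its initial and final states. By unambiguity, $L_i$ has exactly $u_iM_i^\ell v_i$ words of length $\ell$. So the number of words of length $\ell$ on which $L_1$ and $L_2$ differ is
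\[
d_\ell=u_1M_1^\ell v_1+u_2M_2^\ell v_2-2\,u_3M_3^\ell v_3.
\]
By the Cayley--Hamilton theorem, this sequence satisfies a linear recurrence of order at most $N^2+2N$. Hence $L_1\neq L_2$ if and only if $d_\ell\neq0$ for some $\ell<N^2+2N$.

If $d_\ell\neq0$, then $d_\ell\le|\Sigma|^\ell$ has at most $\ell\log_2|\Sigma|$ prime divisors. So some number $\mu$ with $n^{O(1)}$ bits does not divide it. The algorithm tries all such $\ell$ and $\mu$ and computes $d_\ell$ modulo $\mu$. An entry of $M_i^\ell$ is computed recursively from $M_i^\ell=M_i^{\lfloor\ell/2\rfloor}M_i^{\lceil\ell/2\rceil}$ by summing over the intermediate state. The recursion has depth $O(\log\ell)$, and each level stores a constant number of states, exponents, and residues. This takes polynomial space.
\end{proof}

\section{Deciding Regularity of Deterministic Pushdown Automata}\label{sec:reg}

We now reduce regularity to the problem solved in Lemma~\ref{lem:pspace}. Subsection~\ref{sub:revision} recalls the classical approach and proves the pumping property that we use instead. Subsection~\ref{sub:remove} removes the descents, and Subsection~\ref{sub:verify} checks that their removal has preserved the language.

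\subsection{Revision: Pumping the Stack}\label{sub:revision}

The tests of \citet{Ste67} and \citet{Val75} shorten stacks. If the language is regular, a factor can be cut out of every sufficiently high reachable stack without changing the language of the configuration. Valiant's height bound is exponential, which leaves doubly exponentially many configurations. For visibly pushdown automata, \citet{LS19} show that only polynomially many top symbols can matter. They compare two configurations by running them in lockstep, which is possible because the input dictates the stack operations.

We lengthen stacks instead, and we do so only along descents. The number of inserted copies has to be known in advance. The following lemma provides it.

\begin{lemma}\label{lem:periodic}
Let $\B$ be a normalized DPDA with $n$ states, and let $e=n!$. Let $\eta\in\Gamma_0^+$ and $\gamma\in\Gamma_0^*\bot$. For all $p\in Q$, $\alpha\in\Gamma_0^*$, and $z\in\Sigma^*$ there is a number $k_0$ such that
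\[
z\in L_\B(p\alpha\eta^k\gamma)\iff z\in L_\B(p\alpha\eta^{k+e}\gamma)\qquad\text{for all }k\ge k_0.
\]
\end{lemma}
\begin{proof}
We use induction on $|z|$, for all $p$ and $\alpha$ simultaneously. Follow the silent moves from $p\alpha\eta^n$.

Suppose that they empty the stack. For $0\le j\le n$, let $s_j$ be the state after popping $\alpha\eta^j$. Two of these states coincide. By determinism, $\alpha\eta^k$ is then popped silently for every $k$, and the resulting states $s_k$ eventually repeat with a period of at most $n$. This period divides $e$. The claim follows from $L_\B(p\alpha\eta^k\gamma)=L_\B(s_k\gamma)$.

Otherwise the silent moves stop in some $rY\sigma$ where $rY$ is reading. For $k\ge n$ we have $L_\B(p\alpha\eta^k\gamma)=L_\B(rY\sigma\eta^{k-n}\gamma)$. If $z=\eps$, then membership of $z$ depends only on $rY$. If $z=az'$, let $rY\run{a}r'\alpha'$ be the rule for $a$. Then $z$ belongs to the language exactly if $z'\in L_\B(r'\alpha'\sigma\eta^{k-n}\gamma)$, and the induction hypothesis applies.
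\end{proof}

The threshold $k_0$ depends on $z$. For a descent it can be dropped, provided that only finitely many languages occur.

\begin{lemma}\label{lem:insert}
Let $\B$ and $e$ be as in Lemma~\ref{lem:periodic}. Let $qX\eta\run{w}qX$ be a descent of $\B$, and let $\gamma\in\Gamma_0^*\bot$. If the set $\{L_\B(qX\eta^k\gamma)\mid k\ge0\}$ is finite, then
\[
L_\B(qX\gamma)=L_\B(qX\eta^e\gamma).
\]
\end{lemma}
\begin{proof}
Put $L_k=L_\B(qX\eta^k\gamma)$ and $S=\{L_k\mid k\ge0\}$, and let $f(K)=w^{-1}K$. The descent and~\eqref{eq:res} give $f(L_{k+1})=L_k$ for all $k$. Hence $S\subseteq f(S)$. Since $S$ is finite, $f$ permutes $S$. If $\pi$ is the order of this permutation, then $L_k=f^\pi(L_{k+\pi})=L_{k+\pi}$ for all $k\ge0$.

Given a word $z$, choose a multiple $k$ of $\pi$ that exceeds the threshold of Lemma~\ref{lem:periodic}. Then
\[
z\in L_0\iff z\in L_k\iff z\in L_{k+e}\iff z\in L_e.\qedhere
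\]
\end{proof}

\subsection{From Arbitrary to Descent-Free Automata}\label{sub:remove}

For the rest of this section, fix $\A$, $H$, $E$, and $C$ as in Lemma~\ref{lem:normal}, and let $e=|Q|!\ge2$. We change the rules of the automaton step by step, while $H$, $E$, $C$, and $e$ stay the same.

An \emph{alteration} of $\A$ is a normalized DPDA $\B$ with the same $Q$, $\Sigma$, $\Gamma$, $q_0$, and $\bot$ such that $C$ is closed under the moves of $\B$. In particular, $C$ contains all reachable configurations of $\B$. The alteration is \emph{faithful} if $L_\B(c)=L_\A(c)$ for all $c\in C$.

We first show that only short descents at popping heads need to be considered.

\begin{lemma}\label{lem:find}
Given an alteration $\B$, one can decide in polynomial time whether some descent of $\B$ starts in a configuration of $C$. If so, one can compute in polynomial time the head $qX$ and the word $\eta$ of such a descent with $qX$ popping and $|\eta|\le|H|$.
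\end{lemma}
\begin{proof}
Form a graph on the heads in $H$ that are popping in $\B$. It has an edge from $pX$ to $rY$ if $XY\in E$ and $\B$ has a run $pXY\run{u}rY$. The edge is \emph{marked} if there is such a run with $u\neq\eps$. The graph is computable in polynomial time, as observed after Proposition~\ref{prop:post}. We claim that a descent starts in $C$ if and only if some marked edge lies on a cycle.

\underline{$\Leftarrow$}: Take a simple cycle through the marked edge, say $p_0X_0,p_1X_1,\ldots,p_mX_m$ with $p_mX_m=p_0X_0$. Let $\eta=X_1\cdots X_m$. Concatenating the runs for the edges gives a descent from $p_0X_0\eta$ to $p_0X_0$. There is a configuration $p_0X_0\gamma\in C$, and then $p_0X_0\eta\gamma\in C$ by~\eqref{eq:local}. This descent has the additional properties required in the lemma.

\underline{$\Rightarrow$}: Let $qX\eta\run{w}qX$ start in $C$, and write $X\eta=Y_0\cdots Y_m$. Thus $Y_0=Y_m=X$, and $Y_jY_{j+1}\in E$ for $j<m$. For $j<m$, let $r_j$ be the state immediately before the descent pops this occurrence of $Y_j$. The head $r_jY_j$ is popping. It belongs to $H$ because $C$ is closed under the moves of $\B$. The descent splits into runs
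\[
qY_0\run{u_0}r_0Y_0,\qquad r_{j-1}Y_{j-1}Y_j\run{u_j}r_jY_j\quad(0<j<m),\qquad r_{m-1}Y_{m-1}Y_m\run{u_m}qY_m.
\]
Appending the first run to the last one gives an edge from $r_{m-1}Y_{m-1}$ to $r_0Y_0$. So the heads $r_jY_j$ form a closed walk. One of its edges is marked, since $u_0\cdots u_m=w\neq\eps$.
\end{proof}

The basic step makes the head $qX$ behave as if $\eta^e$ had been inserted below it.

\begin{definition}\label{def:pad}
Let $\B$ be an alteration with a descent $qX\eta\run{w}qX$ that starts in $C$. Since $w\neq\eps$, the silent moves from $qX\eta$ stop in some $pY\sigma$, where $pY$ is reading and $Y\sigma$ is a suffix of $X\eta$. The automaton $\B[qX,\eta]$ agrees with $\B$ on all heads other than $qX$. The head $qX$ becomes reading, and its rules are
\[
qX\run{a}r\,\alpha\,\sigma\,\eta^{e-1}\qquad\text{for the rules }pY\run{a}r\alpha\text{ of }\B.
\]
It is accepting exactly if $pY$ is accepting in $\B$.
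\end{definition}

\begin{lemma}\label{lem:pad}
The automaton $\B'=\B[qX,\eta]$ is an alteration of $\A$ in which $qX$ is not popping. If $L(\A)$ is regular and $\B$ is faithful, then $\B'$ is faithful.
\end{lemma}
\begin{proof}
The words $\alpha\sigma\eta^{e-1}$ do not contain $\bot$. They end with $X$, because $\eta$ does and $e\ge2$. So $\B'$ is normalized and $qX$ is not popping.

Let $c=qX\gamma\in C$. All factors of length two of $X\eta$ are in $E$, and $\eta$ ends with $X$. By~\eqref{eq:local} we get
\begin{equation}\label{eq:pumped}
qX\eta^k\gamma\in C\qquad\text{for all }k\ge0.
\end{equation}
In $\B$, silent moves lead from $qX\eta^e\gamma$ to $d=pY\sigma\eta^{e-1}\gamma$. Hence $d\in C$. For each letter, the successor of $c$ in $\B'$ is the successor of $d$ in $\B$, and so it lies in $C$. Thus $\B'$ is an alteration.

Now let $L(\A)$ be regular and $\B$ faithful, and let $K$ be the restriction of $L_\B$ to $C$. By faithfulness and~\eqref{eq:res}, every value of $K$ is a residual of $L(\A)$. So $K$ takes finitely many values. By~\eqref{eq:pumped}, Lemma~\ref{lem:insert} applies to every $c=qX\gamma\in C$, and we obtain
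\[
(\Phi_{\B'}K)(c)=(\Phi_\B K)(d)=K(d)=K(qX\eta^e\gamma)=K(c).
\]
If $c\in C$ has any other head, then $(\Phi_{\B'}K)(c)=(\Phi_\B K)(c)=K(c)$. By Lemma~\ref{lem:unique}, $L_{\B'}$ agrees with $K$ on $C$, and hence with $L_\A$.
\end{proof}

\begin{example}
We adapt an automaton from \citet[Section~5.1]{LS19}. It has the states $p$ and $q$, a rejecting sink, and the rules
\[
pZ\run{a}pXZ\quad(Z\in\{X,\bot\}),\qquad pX\run{b}q,\qquad qX\run{b}q,\qquad p\bot\run{b}q\bot,\qquad q\bot\run{b}q\bot.
\]
All other moves enter the sink without changing the stack. The heads with state $p$ or $q$ are accepting, so the language is $a^*b^*$. Here $e=6$, and $qXX\run{b}qX$ is a descent. Definition~\ref{def:pad} replaces $qX\run{b}q$ by $qX\run{b}qX^6$. The new automaton is descent-free and still accepts $a^*b^*$.

If the last two displayed rules are redirected to the sink, the language becomes $\{a^ib^j\mid j\le i\}$. The same replacement then changes the language, since it adds the word $a^2b^3$.
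\end{example}

A step may create new descents. But it never creates a popping head, and this bounds the number of steps.

\begin{theorem}\label{thm:remove}
One can compute in polynomial time an alteration $\B$ of $\A$ such that no descent of $\B$ starts in $C$. The language $L(\B)$ is regular, and the following are equivalent:
\begin{enumerate}
\item[(a)] $L(\A)$ is regular;
\item[(b)] $\B$ is faithful;
\item[(c)] $L(\B)=L(\A)$.
\end{enumerate}
\end{theorem}
\begin{proof}
The algorithm starts with $\B=\A$ and repeats two steps.
\begin{enumerate}
\item If no descent of $\B$ starts in $C$, return $\B$.
\item Otherwise compute $qX$ and $\eta$ by Lemma~\ref{lem:find}, and replace $\B$ by $\B[qX,\eta]$.
\end{enumerate}

\underline{Complexity:} Each round turns one popping head in $H$ into a head that is not popping, and it leaves all other heads unchanged. So there are at most $|H|$ rounds. A round adds $O(|H|+\log e)$ variables to the straight-line program for the word $\sigma\eta^{e-1}$. It adds at most one further variable per input letter, because the words $\alpha$ already have names. As $\log e=O(|Q|\log|Q|)$, all intermediate automata have polynomial size. Each round therefore takes polynomial time.

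\underline{Correctness:} By Lemma~\ref{lem:pad}, all intermediate automata are alterations. The returned one is descent-free, so its language is regular by Lemma~\ref{lem:ufa}. This also shows that (c) implies (a). Since $q_0\bot\in C$, (b) implies (c). Finally, (a) implies (b) by Lemma~\ref{lem:pad} and induction on the number of rounds.
\end{proof}

Combining the theorem with Lemmas~\ref{lem:normal} and~\ref{lem:ufa} bounds the cost of removing the stack.

\begin{corollary}\label{cor:ufa}
If a DPDA of size $n$ accepts a regular language, then this language has an unambiguous finite automaton with $2^{n^{O(1)}}$ states.
\end{corollary}

One exponential is unavoidable. The language $\{a^{2^n}\}$ has a DPDA of size polynomial in $n$, and every nondeterministic finite automaton for it has more than $2^n$ states.

\subsection{From Regularity to Equivalence}\label{sub:verify}

Condition~(c) of Theorem~\ref{thm:remove} involves $\A$, which may have descents, so Lemma~\ref{lem:pspace} does not apply to it. We test condition~(b) instead. By Lemma~\ref{lem:unique}, this needs only a single move of $\A$.

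\begin{lemma}\label{lem:reduce}
From a DPDA one can compute in polynomial time two descent-free automata $\D_1$ and $\D_2$ such that its language is regular if and only if $L(\D_1)=L(\D_2)$.
\end{lemma}
\begin{proof}
Compute $\A$ by Lemma~\ref{lem:normal} and $\B$ by Theorem~\ref{thm:remove}. The input alphabet of $\D_1$ and $\D_2$ is the disjoint union of $\Sigma$, $\Gamma_0$, and $Q$. Their states are those of $Q$, a copy $\bar q$ of each $q\in Q$, an initial state $\iota$, and a new rejecting sink.
\begin{itemize}
\item The heads $\iota Y$ are reading and not accepting. On a letter $X\in\Gamma_0$ with $XY\in E$, both automata push $X$ and stay in $\iota$. On a letter $q\in Q$ with $qY\in H$, they keep the stack; $\D_1$ enters $\bar q$, and $\D_2$ enters $q$.
\item A head $\bar qX$ has the kind, the acceptance, and the rules that $qX$ has in $\A$. These rules lead to states of $Q$.
\item A head $qX$ with $q\in Q$ is as in $\B$.
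\end{itemize}
All remaining reading moves enter the new sink and keep the stack.

By~\eqref{eq:local}, the first phase loads exactly the configurations of $C$. Writing $K$ for the restriction of $L_\B$ to $C$, we get
\[
L(\D_1)=\bigcup_{q\gamma\bot\in C}\rev(\gamma)\,q\cdot(\Phi_\A K)(q\gamma\bot),
\qquad
L(\D_2)=\bigcup_{q\gamma\bot\in C}\rev(\gamma)\,q\cdot K(q\gamma\bot).
\]
These languages are equal if and only if $\Phi_\A K=K$. By Lemma~\ref{lem:unique} this means that $\B$ is faithful. By Theorem~\ref{thm:remove}, that is equivalent to the regularity of $L(\A)$.

It remains to show that $\D_1$ and $\D_2$ are descent-free. Every move that pops enters $Q$, and $Q$ can be left only for the new sink, which is never left and never pops. A descent pops a symbol and returns to its first state, so it stays within $Q$. It is therefore a descent of $\B$. Every reachable configuration with a state in $Q$ belongs to $C$, because $C$ is closed under the moves of both $\A$ and $\B$. No descent of $\B$ starts there.
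\end{proof}

Our main result follows.

\begin{theorem}\label{thm:main}
It is decidable in polynomial space whether a given DPDA accepts a regular language.
\end{theorem}
\begin{proof}
Compute the automata of Lemma~\ref{lem:reduce} and compare them by Lemma~\ref{lem:pspace}.
\end{proof}

\section{Regularity vs.\ Equivalence}\label{sec:vs}

All steps of our algorithm except the final equivalence test take polynomial time. We show that such a test cannot be avoided, and then describe what would suffice to make it efficient.

\subsection{The Converse Reduction}

\begin{theorem}\label{thm:equiv}
The regularity problem for DPDAs and the equivalence problem for DPDAs that are promised to accept regular languages are many-one reducible to each other in polynomial time. The same holds if only one of the two languages is promised to be regular. In particular, both equivalence problems can be solved in polynomial space.
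\end{theorem}
\begin{proof}
Lemma~\ref{lem:reduce} gives one direction, since descent-free automata accept regular languages and can be converted to ordinary DPDAs in polynomial time.

Conversely, take DPDAs for $L_1,L_2\subseteq\Sigma^*$, and let $a,b,\#$ be new letters. A DPDA of polynomial size accepts
\[
L=\{a^ib^j\#w\mid i=j,\ w\in L_1\}\cup\{a^ib^j\#w\mid i\neq j,\ w\in L_2\}.
\]
It compares $i$ and $j$ on its stack, clears the stack, and starts the appropriate automaton. If $L_1=L_2$, then $L=a^*b^*\#L_1$, which is regular by the promise. If a word $w$ belongs to exactly one of $L_1$ and $L_2$, then $\{u\mid u\#w\in L\}$ is either $\{a^ib^i\mid i\ge0\}$ or its complement in $a^*b^*$. In that case $L$ is not regular.
\end{proof}

\subsection{A Conditional Bound from Identity Testing}

An \emph{algebraic branching program} is a directed acyclic graph with a source and a sink, whose edges are labeled by rational numbers or by noncommuting variables. It computes the sum, over all paths from the source to the sink, of the products of the labels. \citet{BW05} conjectured that polynomial identities of $d\times d$ matrices require branching programs of size exponential in $d$. We use the following weak form as a hypothesis.
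\begin{quote}
(BW) There is a polynomial $P$ such that every nonzero noncommutative polynomial computed by a branching program with at most $2^t$ edges is nonzero on some tuple of rational $P(t)\times P(t)$ matrices.
\end{quote}
None of the preceding results depends on it.

\begin{proposition}\label{prop:bw}
If \textup{(BW)} holds, then the regularity problem for DPDAs is in \textup{\textsc{coRP}}.
\end{proposition}
\begin{proof}
Let $\D_1,\D_2$ be the automata of Lemma~\ref{lem:reduce}; neither accepts $\eps$. Let $f_\ell$ be the sum of the words of length $\ell$ in $L(\D_1)$ minus the corresponding sum for $L(\D_2)$. If the languages differ, then by Lemma~\ref{lem:pspace} some $f_\ell$ with $\ell$ at most exponential is nonzero. Unrolling the automata of Lemma~\ref{lem:ufa} for $\ell$ steps gives a branching program for $f_\ell$ with at most $2^t$ edges, where $t$ is a fixed polynomial in the input size. Let $d=P(t)$.

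Assign to each letter $a$ a $d\times d$ matrix $Z_a$ of new commuting indeterminates, and extend this multiplicatively to words. For a useful nonterminal $A$ of one of the two grammars from Lemma~\ref{lem:grammar}, let $V_A$ be the sum of $Z_w$ over all words $w$ derived from $A$. Its entries are formal power series without constant term. Let $S_1,S_2$ be the start symbols, with $V_{S_i}=0$ if the language is empty. The part of degree $\ell$ of $V_{S_1}-V_{S_2}$ is the value of $f_\ell$ at the matrices $Z_a$. By (BW), the languages are equal if and only if $V_{S_1}=V_{S_2}$.

After deleting useless nonterminals, unambiguity gives
\[
V_A=\sum_{A\to a}Z_a+\sum_{A\to BB'}V_BV_{B'}.
\]
Consider the graph with edges from $A$ to $B$ and $B'$ for each production $A\to BB'$. By~\eqref{eq:star}, $B$ lies in a strictly lower strongly connected component than $A$. Treat the components from the bottom up. The equations for one component form a linear system $V=MV+W$, where $M$ and $W$ are already known and $M$ has no constant terms. Gaussian elimination solves it without row exchanges, as every pivot has constant term~$1$.

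This yields arithmetic circuits with divisions, of polynomial size, for the entries of $V_{S_1}-V_{S_2}$. Computing numerators and denominators separately removes the divisions. Testing whether the resulting commutative circuits for the numerators compute zero is in \textsc{coRP} \citep{IM83}.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have lowered the complexity of the regularity problem for DPDAs from doubly exponential time to polynomial space. Underlying this is a structural fact: if a DPDA accepts a regular language, then polynomially many local changes to its rules produce an equivalent automaton that is descent-free.

The gap between \textsc{P} and \textsc{PSpace} remains open. By Theorem~\ref{thm:equiv}, closing it amounts to determining the complexity of equivalence for DPDAs with regular languages, and DPDAs with finite languages are a natural first case. By Proposition~\ref{prop:bw}, a proof of \textsc{NP}-hardness or \textsc{coNP}-hardness would refute (BW) or put \textsc{NP} inside \textsc{BPP}.

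Our argument uses determinism through~\eqref{eq:res}, which makes the language of each reachable configuration a residual. This fails for unambiguous pushdown automata, where a residual is a disjoint union of the languages of several configurations. We leave open whether descents can be eliminated in that setting.

\end{document}
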